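\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\bG}{\mathbf G}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\g}{\mathfrak g}
\newcommand{\kk}{\mathfrak k}
\newcommand{\p}{\mathfrak p}
\newcommand{\h}{\mathfrak h}
\newcommand{\ft}{\mathfrak t}
\newcommand{\br}{\mathbf r}
\newcommand{\cN}{\mathcal N}
\newcommand{\one}{\mathbf 1}
\newcommand{\Nc}{N^{\Gamma}_{\mathrm{cusp}}}
\newcommand{\Np}{N_{\mathrm{pl}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

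\title{Weyl's law uniformly in the Archimedean type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Maiti extended Weyl's law for cusp forms on split adjoint groups from the spherical spectrum to any fixed Archimedean type $\tau$. We prove the law for congruence subgroups of general semisimple groups, with a power saving, and with constants independent of $\tau$. No relation between $\tau$ and the eigenvalue bound $T$ is required, except that $T$ exceed by a large constant an explicit threshold below which there is no spectrum. The main term is the Plancherel count. It is asymptotic to the classical Weyl term exactly when the Casimir eigenvalue of $\tau$ is $o(T)$. In place of Arthur's multipliers we use wave packets adapted to the highest weight, and polynomials of large degree in the center of the enveloping algebra.
\end{abstract}

\maketitle

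\subsection*{Mathematics Subject Classification} Primary 11F72, 22E55, Secondary 58J50.

\section{Introduction}

In this article we prove Weyl's law for cusp forms uniformly in the Archimedean type. This strengthens the theorem of Maiti \cite{Ma}, where the type is arbitrary but fixed.

Let $\bG$ be a connected semisimple group over $\Q$, none of whose $\Q$-simple factors has a compact group of real points. Put $G=\bG(\R)$. Let $K$ be a maximal compact subgroup, $\g=\kk\oplus\p$ the Cartan decomposition, $X=G/K$ and $d=\dim X$. We give $\g$ the inner product defined by the Killing form and the Cartan involution. This fixes a metric on $X$, and a Haar measure on $G$ once $K$ is given mass $1$.

By a \emph{congruence subgroup} we mean an arithmetic subgroup $\Gamma\subset\bG(\Q)$ which contains the image of a congruence subgroup of the simply connected cover. The usual congruence subgroups are included. If $\bG$ is split with no factor of type $A_1$, all arithmetic subgroups are included \cite{Mat}. Let $Z_\Gamma$ be the intersection of $\Gamma$ with the center of $G$, so that $\vol(\Gamma\backslash X)=|Z_\Gamma|\vol(\Gamma\backslash G)$.

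Let $(\tau,V_\tau)$ be an irreducible unitary representation of $K$, trivial on $Z_\Gamma$. We write $L^2(\Gamma\backslash G,\tau)$ for the space of square integrable $\phi:\Gamma\backslash G\to V_\tau$ with $\phi(gk)=\tau(k)^{-1}\phi(g)$. The negative of the Casimir element $\Omega$ defines a self-adjoint operator $\Delta_\tau$ on it. Let $\Nc(T,\tau)$ be the number of eigenvalues $\le T$ of $\Delta_\tau$ on the cuspidal subspace, with multiplicity. For a Riemannian orbifold $\mathcal M$ of dimension $m$ put $C(\mathcal M)=\vol(\mathcal M)/((4\pi)^{m/2}\Gamma(m/2+1))$. Weyl's law for fixed $\tau$, conjectured by Sarnak \cite{Sa} and by M\"uller, is the statement
\begin{equation}\label{weyl}
\Nc(T,\tau)\sim C(\Gamma\backslash X)\dim(\tau)\,T^{d/2},\qquad T\to\infty .
\end{equation}

Selberg proved \eqref{weyl} for congruence subgroups of $SL_2(\mathbb Z)$, and Donnelly \cite{Do} proved the upper bound in general. The case of $SL_3(\mathbb Z)$ and trivial $\tau$ is due to Miller \cite{Mi}, and that of $SL_n$ and any fixed $\tau$ to M\"uller \cite{Mu1}. Lindenstrauss and Venkatesh \cite{LV} treated split adjoint groups and trivial $\tau$, and Maiti \cite{Ma} extended their theorem to any fixed $\tau$. M\"uller \cite{Mu2} has since obtained \eqref{weyl} for fixed $\tau$ for inner forms of $GL_n$, quasi-split classical groups and $G_2$ over number fields.

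For trivial $\tau$, remainder terms were given by Lapid and M\"uller \cite{LM}, by Finis and Matz \cite{FM}, and by Finis and Lapid \cite{FL}, who save a power of $T$ for all simply connected simple Chevalley groups. Varying Archimedean types have been studied for discrete series by Shin and Templier \cite{ST}, and for $GL_2$ by Brumley and Mili\'cevi\'c \cite{BM}.

When $\tau$ varies, the main term has to be replaced by the Plancherel count
\[
\Np(T,\tau)=\int_{\{\pi\in\widehat G\,:\,-\pi(\Omega)\le T\}}[\pi|_K:\tau]\,d\mu_{\mathrm{pl}}(\pi).
\]
Equivalently, $\Np(T,\tau)$ is the trace, at a point of the diagonal, of the kernel of $\one_{(-\infty,T]}(\Delta_\tau)$ on $L^2(G,\tau)$. Only this second description will be used.

Let $\ft$ be a Cartan subalgebra of $\kk$, and let $i\ip{\lambda}{\cdot}$, with $\lambda\in\ft$, be a highest weight of $\tau$. Let $c_\tau\ge0$ be the Casimir eigenvalue of $\tau$. Put $n=\lfloor d/2\rfloor$. The eigenvalues of $\ad\lambda$ on $\p_\C$ are $\pm i\beta_1,\dots,\pm i\beta_n$, where $\beta_1\ge\dots\ge\beta_n\ge0$, together with $0$ if $d$ is odd. Define
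\[
e_\tau=\beta_1+\dots+\beta_n,\qquad T_\tau=e_\tau-c_\tau .
\]
We shall see that $\Delta_\tau\ge T_\tau$. Our result is the following.

\begin{theorem*}
Let $\Gamma$ be a congruence subgroup of $\bG(\Q)$. There are $\delta=\delta(\bG)>0$ and $U_0=U_0(\bG,\Gamma)$ such that, for every $\tau$ trivial on $Z_\Gamma$ and every real $T$ with $U=T-T_\tau\ge U_0$,
\begin{equation}\label{main}
\Nc(T,\tau)=\vol(\Gamma\backslash X)\,\Np(T,\tau)\,\bigl(1+O(U^{-\delta})\bigr).
\end{equation}
Moreover $\Np(T,\tau)\asymp\dim(\tau)\,U^{d/2-n}\prod_{j=1}^n(U+\beta_j)$. The implied constants depend only on $\bG$ and $\Gamma$.
\end{theorem*}

There is no spectrum when $U<0$, and for fixed $\tau$ there is no asymptotic formula with $U$ bounded. In this sense the theorem covers the whole range. It has the following explicit consequences.

\begin{corollary}\label{cor1}
For all $\tau$ and $T$ with $E=T+c_\tau\ge1$,
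\[
\Nc(T,\tau)=C(\Gamma\backslash X)\dim(\tau)\,E^{d/2}\bigl(1+O(E^{-\delta}+\beta_1/E)\bigr).
\]
The term $\beta_1/E$ may be omitted if $T\ge0$. In particular, \eqref{weyl} holds along a sequence of pairs $(T,\tau)$ with $T\to\infty$ if and only if $c_\tau=o(T)$.
\end{corollary}

\begin{corollary}\label{cor2}
Give $\Gamma\backslash G$ the left invariant metric defined by the inner product on $\g$. The number of eigenvalues $\le S$ of its Laplacian on the whole space $L^2_{\mathrm{cusp}}(\Gamma\backslash G)$ is $C(\Gamma\backslash G)S^{\dim G/2}(1+O(S^{-\delta}))$.
\end{corollary}

Our exponent $\delta$ is small. For fixed $\tau$ one expects every $\delta<1/2$ to be admissible, and we do not prove this. We also say nothing about non-congruence subgroups.

The arithmetic input is the observation of \cite{LV} that the parameters of an Eisenstein series at $\infty$ and at a prime are related. We exploit it by the amplification method of \cite{FL}. For this one has to localize the imaginary part of the infinitesimal character. Arthur's multipliers, used in \cite{Ma}, grow exponentially in the real part, which can be as large as $\lambda$. We use polynomial multipliers instead, together with a deformation argument in the unitary dual.

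Our test functions are wave packets, in the spirit of the microlocalized vectors of Nelson and Venkatesh \cite{NV}, with a width that depends on the direction. The Plancherel count is estimated from Bismut's formula \cite{Bi}, which was used for large times in \cite{SST}. We compare it with the Landau level density of Colin de Verdi\`ere \cite{CV} and Demailly \cite{De}.

Section 2 introduces the test functions, and Section 3 estimates $\Np$. Section 4 computes the action of the center of the enveloping algebra, and Section 5 constructs the multipliers. Section 6 bounds the non-central terms. In Section 7 we show that the Poincar\'e series of our test functions are almost cuspidal. Section 8 deals with the cusps, and Section 9 completes the proofs.

\section{Preliminaries}

We write $U=R^2$ and assume that $R$ is large. The letters $c$ and $C$ denote positive constants which may change from line to line. As exponents they depend only on $\bG$. No constant depends on $\tau$ or $R$. Since maximal compact subgroups are conjugate, we may assume that $\p$ contains the Lie algebra of a maximal $\Q$-split torus. The base point of $X$ is $o$.

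Two general facts will be used several times. First, given a bounded number of vectors $\zeta$ in a Hermitian space of bounded dimension, there is an orthonormal basis of linear forms $\ell$ with $|\ell(\zeta)|\gg|\zeta|$ for all of them; a random basis works. We call such forms \emph{generic}. Second, let $f$ range over a finite dimensional space of real analytic functions on a connected manifold. Then, by \cite[Prop.~3.4]{KM},
\begin{equation}\label{remez}
\operatorname{meas}\{|f|\le\epsilon\|f\|\}\ll\epsilon^{c}\quad\text{on any fixed compact set, for }f\neq0 .
\end{equation}

\subsection{A weighted norm}
Let $v\in V_\tau$ be a unit vector of highest weight $i\ip\lambda\cdot$. It generates an irreducible representation $\tau^\circ$ of the identity component $K^\circ$. The restriction of $\tau$ to $K^\circ$ is a sum of $K$-conjugates of $\tau^\circ$. We regard all weights of $\ft$ as elements of $\ft$, as we did for $\lambda$. Then $c_\tau=|\lambda+\rho_c|^2-|\rho_c|^2$, where $\rho_c$ is the half sum of the positive roots of $\kk$.

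For each simple ideal $\g_i$, decompose $\kk\cap\g_i$ and $\p\cap\g_i$ orthogonally into irreducible $\ft$-modules, which are lines and planes. Choose an orthonormal basis $(e_a)$ of $\g$ adapted to these decompositions. Put
\[
b_a=|[\lambda,e_a]|,\qquad r_a=(R^2+b_a)^{1/2},\qquad Y_a=e_a/r_a ,
\]
\[
\br=\prod_{e_a\in\p}r_a=R^{d-2n}\prod_{j=1}^n(R^2+\beta_j),\qquad M=\br\dim(\tau).
\]
Let $|\cdot|_*$ be the norm on $\g$ for which the $Y_a$ are orthonormal. If $[e_a,e_{a'}]$ has a component along $e_{a''}$, then $b_{a''}\le b_a+b_{a'}$, and so $r_{a''}\le r_a+r_{a'}$. This and the invariance of the Killing form give
\begin{equation}\label{bracket}
|[Y,Y']|_*\ll R^{-1}|Y|_*|Y'|_*,\qquad |\ip{\lambda}{[Y_a,Y]}|\le b_ar_a^{-2}|Y|_* .
\end{equation}

\begin{lemma}\label{first}
Let $w$ be a smooth unit vector of weight $\pm\lambda$ in a unitary representation of $G^\circ$. Then $\sum_{e_a\in\p}\|e_aw\|^2\ge e_\tau$. If this sum is at most $e_\tau+4R^2$, then $\|e_aw\|\le2r_a$ for $e_a\in\p$, and $\|\exp(Y)w-w\|\ll|Y|_*$ for $Y\in\p$.
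\end{lemma}

\begin{proof}
Let $e_a,e_{a'}$ span one of the planes in $\p$. Their bracket lies in $\kk$ and commutes with $\ft$, so it lies in $\ft$. Hence
\[
b_a=|\ip{[e_a,e_{a'}]w}{w}|\le\|e_aw\|^2+\|e_{a'}w\|^2 .
\]
Summing over the planes gives the first claim. Under the second hypothesis each line or plane contributes at most $b_a+4R^2$. Finally $\|\exp(Y)w-w\|\le\|Yw\|$.
\end{proof}

Since $\Delta_\tau+c_\tau=-\sum_{e_a\in\p}e_a^2$, the lemma applied to the functions $\phi_v(x)=\ip{\phi(x)}{v}$ gives $\Delta_\tau\ge T_\tau$, both on $G$ and on $\Gamma\backslash G$. Put $D=(\Delta_\tau-T_\tau)^{1/2}$.

\subsection{Infinitesimal characters and multipliers}
Let $\h$ be the centralizer of $\ft$ in $\g_\C$. It is a Cartan subalgebra, with Weyl group $W$. We write $\Lambda=\re\Lambda+i\im\Lambda$ with respect to the real span of the roots in $\h^*$. Put $\Lambda_\tau=i\ip{\lambda}{\cdot}\in\h^*\subset\g_\C^*$.

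Let $\Sigma\subset\h^*$ be the $W$-stable set of infinitesimal characters of the irreducible unitary representations $\pi$ of $G^\circ$ which contain $\tau^\circ$. For $\Lambda\in\Sigma$ put $D(\Lambda)=(-\pi(\Omega)-T_\tau)^{1/2}$, which is real by Lemma \ref{first}. Let $\Sigma_R=\{\Lambda\in\Sigma:D(\Lambda)\le R\}$.

For a $W$-invariant polynomial $p$ on $\h^*$, let $Z_p$ be the central element of the enveloping algebra with eigenvalues $p(\Lambda)$. We let it act on functions on $G$ through the left regular representation $L$. It is then a bi-invariant differential operator, and so it also acts on $\Gamma\backslash G$. On a constituent $\pi$ of the right regular representation it acts by the infinitesimal character of $\pi^\vee$. The constituents which contribute to our spaces are those for which $\pi^\vee$ contains $\tau$. Thus bounded $W$-invariant Borel functions on $\Sigma$ act on $L^2(G,\tau)$ and on $L^2(\Gamma\backslash G,\tau)$.

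A \emph{multiplier} is a bounded function on $\Sigma$ of the form $p(\Lambda)h(D(\Lambda))$. Here $p$ is an invariant polynomial of any degree, and $h$ is even and integrable, with Fourier transform supported in $[-C,C]$. The operators $\cos(tD)$ have propagation speed $1$ \cite{CGT}. So a multiplier enlarges supports by $O(1)$, and it commutes with summation over $\Gamma$.

\subsection{Test functions}
We identify $\p$ with $\R^d$ by $Y=\sum y_aY_a$. On $|y|\le R^{1/2}$, the measure of $X$ at $\exp(Y)o$ is $\br^{-1}j(y)\,dy$ with $j=1+O(R^{-1})$. Fix a smooth function $\psi$ supported in $|y|\le1$ and equal to $1$ on $|y|\le1/2$. For a Schwartz function $F$ on $\R^d$ put
\[
s_F(\exp(Y)k)=\br^{1/2}\psi(R^{-1/2}y)F(y)\,\tau(k)^{-1}v .
\]
Then $\|s_F\|\ll\|F\|_2$. If $F$ is supported in the unit ball, $s_F$ is supported within distance $1/R$ of $o$. We write $\cN(F)$ for a Schwartz norm of $F$ whose order is bounded in terms of $\bG$; the order may grow from line to line.

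For $x\in G$ and compactly supported $u\in L^2(G,\tau)$, define $P_xu(g)=\sum_{\gamma\in\Gamma}u(x^{-1}\gamma g)$. Unfolding gives
\begin{equation}\label{unfold}
\ip{P_xu}{P_xu'}=\sum_{\gamma\in\Gamma}\ip{L(x^{-1}\gamma x)u}{u'} .
\end{equation}
For $B\ge2$ let $G_B=\{x\in G:\dist(xo,o)\le\log B\}$. This set has volume $O(B^C)$. If $x\in G_B$ and $u,u'$ are supported in a fixed ball, then \eqref{unfold} has $O(B^C)$ non-zero terms. In particular $\|P_xu\|\ll B^C\|u\|$.

\begin{lemma}\label{frame}
Let $R^{-1}\le\eta\le1$. Let $F\ge0$ be supported in $|y|\le\eta$, with $\int F=1$, and put $s=s_F$.

\textup{(a)} Let $\phi\in L^2(\Gamma\backslash G,\tau)$ be a unit eigenfunction of $D$ with eigenvalue $\le R$. Then $\|\phi_v\|^2=1/\dim(\tau)$, and the function $x\mapsto\br^{1/2}\ip{\phi}{P_xs}-\phi_v(x)$ has norm $O(\eta\|\phi_v\|)$ in $L^2(\Gamma\backslash G)$.

\textup{(b)} We have $M\|\one_{[0,R]}(D)s\|^2=(1+O(\eta))\Np(T_\tau+R^2,\tau)$. For every bounded interval $I$, the quantity $M\|\one_I(D)s\|^2$ is at most a constant times the contribution of $\{D\in I\}$ to $\Np$.
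\end{lemma}

\begin{proof}
The norm of $\phi_v$ is given by Schur orthogonality. By unfolding,
\[
\br^{1/2}\ip{\phi}{P_xs}=\int F(y)\phi_v(x\exp Y)j(y)\,dy .
\]
So (a) follows from Lemma \ref{first}.

For (b), let $w$ be the vector in the range of $\one_I(D)$ which represents the functional $u\mapsto\ip{u(1)}{v}$ on that range. By Schur's lemma, $\dim(\tau)\|w\|^2$ is the contribution of $\{D\in I\}$ to $\Np$. Also
\[
\br^{1/2}\one_I(D)s=\int F(y)L(\exp Y)w\,j(y)\,dy .
\]
This gives the upper bound. Under $L(K)$ the vector $w$ transforms like $v$, and $-L(\Omega)=\Delta_\tau$. So for $I=[0,R]$ we can apply Lemma \ref{first} to $w$, which gives the asymptotic formula.
\end{proof}

\section{Plancherel measure and estimates}

Put $\mu(u)=\Np(T_\tau+u,\tau)/\dim(\tau)$. Let $\nu(u)$ be the distribution function of the convolution of the following measures on $[0,\infty)$: the $n$ measures $\frac{\beta_j}{2\pi}\sum_{k\ge0}\delta_{2k\beta_j}$, read as $du/4\pi$ if $\beta_j=0$, and the measure $du/(2\pi\sqrt u)$ if $d$ is odd. The $j$-th measure is obtained from $du/4\pi$ by rounding down to a multiple of $2\beta_j$. Hence
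\begin{equation}\label{nu}
u^{d/2}\le(4\pi)^{d/2}\Gamma(d/2+1)\,\nu(u)\le(u+2e_\tau)^{d/2},
\qquad \nu(u)\asymp\br\ \text{ for }u\asymp R^2 .
\end{equation}

\begin{lemma}\label{planch}
We have
\[
\nu(R^2-R^{2-c})-O(\br R^{-c})\le\mu(R^2)\le\nu(R^2+R^{2-c})+O(\br R^{-c}).
\]
In particular $\Np(T_\tau+R^2,\tau)\asymp M$.
\end{lemma}

\begin{proof}
For $V=\p$ or $\kk$, and $Y\in\kk_\C$, let $J_V(Y)$ be the product of $x/\sinh x$ over the pairs $\pm x$ of eigenvalues of $\frac i2\ad Y$ on $V_\C$. Bismut's formula \cite[Thm.~6.1.1]{Bi}, for the identity element, states that for $t>0$
\[
\tr e^{-t\Delta_\tau}(o,o)=\frac{e^{-c_0t}}{(4\pi t)^{\dim G/2}}\int_\kk\frac{J_\p(Y)}{J_\kk(Y)}\tr\tau(e^{-iY})\,e^{-|Y|^2/4t}\,dY,
\]
where $c_0$ depends only on $G$. It is stated for connected groups, and we apply it to each constituent of $\tau|_{K^\circ}$. By Kirillov's character formula,
\[
J_\kk(Y)^{-1}\tr\tau(e^{-iY})=\dim(\tau)\int_Ke^{\ip{\Ad(k)(\lambda+\rho_c)}{Y}}dk .
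\]
Let $\hat\mu,\hat\nu$ be the Laplace transforms of $d\mu,d\nu$. Summing geometric series gives $\hat\nu(t)=e^{te_\tau}(4\pi t)^{-d/2}J_\p(2t\lambda)$. Since $J_\p$ is $K$-invariant, completing the square gives
\begin{equation}\label{gauss}
\hat\mu(t)=\hat\nu(t)\,e^{(|\rho_c|^2-c_0)t}\;\mathbb E\,\frac{J_\p(2t\lambda+2t\rho_c+\sqrt{2t}\,Z)}{J_\p(2t\lambda)},
\end{equation}
where $Z$ is a standard Gaussian vector in $\kk$.

Put $H=R^{1/10}$ and $t=z/R^2$, where $z$ lies in the closed disc with diameter $[1/2,8H^2]$. On this disc $|\hat\nu(t)|\le\hat\nu(1/(2R^2))\ll\br$. Let $\mu^*(t)$ be the right side of \eqref{gauss} with the expectation restricted to $|Z|\le R^{1/2}$.

Suppose first that $z$ is real. The function $\log(x/\sinh x)$ is Lipschitz on $\R$, and the eigenvalues of a Hermitian matrix are Lipschitz in the matrix. So the quotient in \eqref{gauss} is $O(e^{|Z|})$. Hence $\hat\mu\ll\br$ and $\hat\mu-\mu^*\ll\br e^{-cR}$ on the diameter. The first bound extends to the disc, because $d\mu$ is positive.

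For complex $z$, the numbers $t\beta_j$ lie in a sector $|\arg x|\le\pi/2-cH^{-2}$. Within a small multiple of $H^{-2}$ of this sector, the logarithmic derivative of $x/\sinh x$ is $O(H^2)$. The matrix $t\ad\lambda$ is normal, so the perturbation in \eqref{gauss} moves its eigenvalues by $O(HR^{-1/2})$. Therefore $\mu^*$ is holomorphic on the disc, and $\mu^*=\hat\nu+O(\br H^3R^{-1/2})$.

Let $z=1+i\xi$ with $0<|\xi|\le H$. The diameter subtends an angle at least $\pi/2+c/H$ at $z$. So its harmonic measure in the half disc containing $z$ is $\gg1/H$. The two constants theorem gives $\hat\mu-\mu^*\ll\br e^{-cR/H}$ at $z$. Thus the Fourier transforms of the measures
\[
\br^{-1}e^{-u}d\mu(R^2u)\quad\text{and}\quad\br^{-1}e^{-u}d\nu(R^2u),
\]
which have mass $O(1)$, differ by $O(H^{-2})$ on $[-H,H]$.

Let $k\ge0$ be a Schwartz function of integral $1$ with $\hat k$ supported in $[-1,1]$. For $a=1\pm H^{-1/2}$, test both measures against the convolution of $e^u\one_{[-1,a]}(u)$ with $Hk(Hu)$. The two results differ by $O(H^{-1})$. On $u\ge0$ the test function lies between $e^u\one_{u\le a-H^{-1/2}}$ and $e^u\one_{u\le a+H^{-1/2}}$, up to $O(H^{-1/2})$. This proves the inequalities. The last claim follows from \eqref{nu}.
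\end{proof}

Put $\eta_0=1/(4\dim\h)$. Suppose that $d$ is odd or that $\beta_n\le R^{2-\eta_0}$. Then one of the factors of $d\nu$ gives each interval of length $O(R^{2-c})$ at most $O(R^{-c'})$ times the mass it gives $[0,2R^2]$, for some $c'>0$. So Lemma \ref{planch} implies that, in this case,
\begin{equation}\label{window}
\mu\bigl((R+R^{1/2})^2\bigr)-\mu\bigl((R-R^{1/2})^2\bigr)\ll\br R^{-c}.
\end{equation}

\section{Action of the center on test functions}

In this section $p$ is a $W$-invariant polynomial whose degree is bounded in terms of $\bG$. We extend it to an invariant polynomial on $\g_\C^*$, and put
\[
\|p\|=\sup\{|p(\Lambda)|:\Lambda\in\h^*,\ |\Lambda-\Lambda_\tau|\le R\}.
\]
Regard $\tilde p(\xi)=p(\Lambda_\tau+\xi)$ as a polynomial in the variables $\xi_a=\xi(Y_a)$. Call $a$ \emph{slow} if $b_a\le R^{3/2}$, and \emph{fast} otherwise. Let $p_0$ be obtained from $\tilde p$ by setting $\xi_a=0$ unless $a$ is slow and $e_a\in\p$. Let $|p_0|$ be the largest absolute value of its coefficients.

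\begin{lemma}\label{coeff}
The coefficients of $\tilde p$ are $O(\|p\|)$. Those of monomials containing a fast variable are $O(R^{-1/4}\|p\|)$.
\end{lemma}

\begin{proof}
Identify $\g_\C^*$ with $\g_\C$ by the Killing form, so that $\xi=\sum\pm r_a\xi_ae_a$. Consider the polydisc $|r_a\xi_a|^2\le R(R+b_a)$. Its radii are at least $1$, and at least $R^{1/4}$ for fast $a$. By Cauchy's inequalities it suffices to show that $\tilde p\ll\|p\|$ on it.

The operator $\ad\Lambda_\tau$ is Hermitian; let $m_j$ be its eigenvalues. In an orthonormal eigenbasis, the $(j,k)$ entry of $\ad e_a$ vanishes unless $|m_j-m_k|=b_a$. So the $(j,k)$ entry of $\ad\xi$ is $O(R^{1/2}(R+|m_j-m_k|)^{1/2})$. If $z\in\C$ has distance at least $\varrho\ge R$ from every $m_j$, then
\[
R+|m_j-m_k|\le3|m_j-z||m_k-z|/\varrho .
\]
Hence $|\ad\Lambda_\tau-z|^{-1/2}(\ad\xi)|\ad\Lambda_\tau-z|^{-1/2}$ has norm $O((R/\varrho)^{1/2})$. It follows that, for $0\le t\le1$, the spectrum of $\ad(\Lambda_\tau+t\xi)$ lies in the union of the discs $|z-m_j|\le CR$.

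The semisimple parts of $\Lambda_\tau+t\xi$ define a path in $\h^*/W$. Lift it to a continuous path $\Lambda(t)$ in $\h^*$ starting at $\Lambda_\tau$. The value of each root on $\Lambda(t)$ stays in one component of the union of the discs. So $\Lambda(1)=\Lambda_\tau+O(R)$, and $\tilde p(\xi)=p(\Lambda(1))\ll\|p\|$.
\end{proof}

\begin{lemma}\label{symbol}
For every Schwartz function $F$,
\[
\bigl|(Z_ps_F-s_{p_0(-\partial)F})(\exp Y)\bigr|\ll R^{-1/8}\|p\|\,\cN(F)\,\br^{1/2}(1+|y|)^{-d-1}.
\]
\end{lemma}

\begin{proof}
For $e_a\in\kk$ put $\tau_a=\tau(Y_a)-\Lambda_\tau(Y_a)$. By \eqref{bracket}, the commutator of two such operators is a linear combination of $1$ and the $\tau_a$ with bounded coefficients. If $e_a\in\ft$, then $\tau_av=0$. Otherwise $\tau_a$ is a bounded combination of a raising operator, which kills $v$, and its adjoint; in this case $\|\tau_av\|^2\ll b_a/r_a^2$.

Move the raising operators to the right and their adjoints to the left. This shows that $\ip{\mathbf mv}{v}\ll1$ for every monomial $\mathbf m$ of bounded degree in the $\tau_a$. Applied to $\mathbf m^*\mathbf m$, it gives $\|\mathbf mv\|\ll1$. If $a$ is slow, we get
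\begin{equation}\label{slowk}
\|\mathbf m\tau_av\|^2=\ip{\mathbf m^*\mathbf m\tau_av}{\tau_av}\ll\|\tau_av\|\ll R^{-1/4}.
\end{equation}

Represent a section $u$ by the function $Y\mapsto u(\exp Y)$ on $\p$, and write $\mathsf A=\ad Y$. The formula for the derivative of the exponential map gives
\begin{equation}\label{left}
L(Y')=\begin{cases}
\tau(Y')-\partial_{[Y',Y]},&Y'\in\kk,\\
-\partial_{(\mathsf A\coth\mathsf A)Y'}-\tau\bigl(\tanh(\mathsf A/2)Y'\bigr),&Y'\in\p.
\end{cases}
\end{equation}
By \eqref{bracket}, $\mathsf A$ has norm $O(|y|/R)$ with respect to $|\cdot|_*$. Put $L_a=L(Y_a)-\Lambda_\tau(Y_a)$. On $|y|\le R^{1/2}$ we obtain
\[
L_a=\tau_a+R^{-1}\mathcal O_a\quad(e_a\in\kk),\qquad
L_a=-\partial_{y_a}-\tfrac i2\ip{\lambda}{[Y,Y_a]}+R^{-1}\mathcal O_a\quad(e_a\in\p).
\]
Here $\mathcal O_a$ is a linear combination of $1$, the $\partial_{y_{a'}}$ and the $\tau_{a'}$. Its coefficients are scalar functions of $y$, all of whose derivatives are $O((1+|y|)^3)$. By \eqref{bracket}, the linear form $y\mapsto\ip{\lambda}{[Y,Y_a]}$ has norm at most $1$, and at most $R^{-1/2}$ if $a$ is slow.

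Consequently a monomial of bounded degree in the $L_a$ maps $s_F$ to a section bounded by $O(\cN(F)\br^{1/2}(1+|y|)^{-d-1})$. Suppose that all its indices are slow. At the cost of $R^{-1/2}$ times this bound, we may replace each $L_a$ by $\tau_a$ or by $-\partial_{y_a}$, and ignore the derivatives of $\psi(R^{-1/2}y)$. If some $\tau_a$ occurs, \eqref{slowk} then gains a factor $R^{-1/8}$.

By Duflo's theorem \cite{Du}, $Z_p$ is the symmetrization of $\mathcal Jp$, where $\mathcal J$ is a fixed constant coefficient operator on $\g^*$ with constant term $1$. In the variables $\xi_a$ each derivative gains a factor $1/r_a\le1/R$. So $Z_p$ acts as the symmetrization, in the $L_a$, of a polynomial whose coefficients differ from those of $\tilde p$ by $O(R^{-1}\|p\|)$. Lemma \ref{coeff} disposes of the monomials with a fast index, and the lemma follows.
\end{proof}

\begin{lemma}\label{location}
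\textup{(a)} If $\Lambda\in\Sigma_{2R}$, then $p(\Lambda)\ll|p_0|+R^{-1/8}\|p\|$.

\textup{(b)} Every $\Lambda\in\Sigma$ has a $W$-conjugate within distance $O(R+D(\Lambda))$ of $\Lambda_\tau$.
\end{lemma}

\begin{proof}
(a) Let $\pi$ be a representation which gives rise to $\Lambda$, and embed $\tau^\circ$ isometrically in it. On compactly supported sections of type $\tau^\circ$, the map $\iota(u)=\int_{G^\circ/K^\circ}\pi(g)u(g)\,dg$ intertwines $L$ with $\pi$, and $\|\iota(u)\|\le\|u\|_{L^1}$. Fix $F\ge0$ of integral $1$ and sufficiently small support. By Lemma \ref{first}, $\|\iota(s_F)\|\ge\br^{-1/2}/2$. Since $\iota(Z_ps_F)=p(\Lambda)\iota(s_F)$, the claim follows from Lemma \ref{symbol}.

(b) Increasing $R$, we may assume that $\Lambda\in\Sigma_R$. Choose $\Lambda$ in its orbit so that $\varrho=|\Lambda-\Lambda_\tau|$ is minimal, and suppose that $\varrho\ge R$. Take $p(\zeta)=\prod_{w\in W}\ell(w\zeta-\Lambda_\tau)$, with $\ell$ generic for the vectors $w\Lambda-\Lambda_\tau$. By (a) and Lemma \ref{coeff},
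\[
\prod_w|w\Lambda-\Lambda_\tau|\ll\|p\|\le\prod_w(|w\Lambda_\tau-\Lambda_\tau|+R).
\]
For $w\ne1$ the factor on the right is at most $3|w\Lambda-\Lambda_\tau|$. Comparing the factors with $w=1$ gives $\varrho\ll R$.
\end{proof}

\section{Two approximation lemmas}

For an integer $m\asymp R$, let $h_m$ be the convolution of $\one_{[-2R,2R]}$ with the probability density proportional to $(\sin(x/R)/(x/R))^{2m}$. Its Fourier transform is supported in $[-2m/R,2m/R]$. The normalizing constant of the density is $O(m^{1/2}/R)$. Hence $0\le h_m\le1$, and
\begin{equation}\label{hm}
h_m(x)=1+O(R^{-10})\quad(|x|\le R),\qquad
h_m(x)\ll m^{1/2}(2R/|x|)^{2m}\quad(|x|\ge4R).
\end{equation}

\subsection{Localizing the imaginary part}

\begin{lemma}\label{localize}
For every sufficiently small $\sigma>0$ there is $c_\sigma>0$ with the following property. The set $\Sigma_R$ is covered by finitely many $W$-stable sets $S_0,S_1,S_2,\dots$, and there are multipliers $f_j$, $j\ge1$, such that:

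\textup{(a)} $\|\one_{S_0}P_xs_F\|\ll B^CR^{-c_\sigma}\cN(F)$ for all $F$ and all $x\in G_B$;

\textup{(b)} $|f_j|\gg1$ on $S_j$, and $\sum_{j\ge1}|f_j|^2\ll R^{C\sigma}$ on $\Sigma$;

\textup{(c)} for $j\ge1$, the set $\im S_j$ lies in the $W$-orbit of a ball of radius $O(R^{C\sigma})$.

\noindent The constant $C$ does not depend on $\sigma$.
\end{lemma}

\begin{proof}
A \emph{flat} is an intersection of root hyperplanes in $\h^*$; the whole space is allowed. Let $\mathcal V_k$ be the union of the flats of dimension $k$. Put $d_k(\Lambda)=\min(1,\dist(\Lambda,\mathcal V_k)/R)$ and $d_{-1}=1$. Let $m_0$ be $|W|$ times the number of flats, and put
\[
A=4m_0,\qquad \epsilon_k=R^{-\sigma A^{2(k-\dim\h)}}\quad(-1\le k\le\dim\h).
\]
Let $k\ge0$ be the least index such that $d_k<\epsilon_k$ on all of $\Sigma_{2R}$. It exists because $d_{\dim\h}=0$. Put $\epsilon=\epsilon_{k-1}$, so that $\epsilon^{A^2}=\epsilon_k\ge R^{-\sigma}$. Define
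\[
S_0=\{\Lambda\in\Sigma_R:d_{k-1}(\Lambda)<\epsilon^A\}.
\]

\emph{Step 1: proof of} (a). If $k=0$, then $S_0$ is empty. Otherwise there is $\Lambda_0\in\Sigma_{2R}$ with $d_{k-1}(\Lambda_0)\ge\epsilon$. By Lemma \ref{location}(b) we may take $\Lambda_0=\Lambda_\tau+O(R)$. For each flat $V$ of dimension $k-1$, choose a unit linear form $\ell_V$ on $\h^*/V$ which is generic for the vectors $w\Lambda_0$. Put
\[
p(\zeta)=\prod_V\prod_{w\in W}\frac{\ell_V(w\zeta)}{|\ell_V(w\Lambda_0)|+R}.
\]
Each factor is $O(1)$ for $\zeta=\Lambda_\tau+O(R)$. Hence $\|p\|\ll1$, and $p\ll\epsilon^A$ on $S_0$. Also $|p(\Lambda_0)|\gg\epsilon^{m_0}$. For small $\sigma$, Lemma \ref{location}(a) gives $|p_0|\gg\epsilon^{m_0}$.

Put $\vartheta=\epsilon^{2m_0}$ and $q(\xi)=p_0(-i\xi)$. Write $F=p_0(-\partial)F_1+F_2$, where
\[
\hat F_1=\frac{\bar q\,\hat F}{|q|^2+\vartheta^2},\qquad \hat F_2=\frac{\vartheta^2\hat F}{|q|^2+\vartheta^2}.
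\]
Then $\|F_1\|_2\le\vartheta^{-1}\|F\|_2$ and $\cN(F_1)\ll\vartheta^{-C}\cN(F)$. On the unit cube centered at $\xi$ we have $\sup|q|\gg(1+|\xi|)^{-m_0}|p_0|$. Applying \eqref{remez} on each cube, we find $\|F_2\|_2\ll\epsilon^c\cN(F)$. By Lemma \ref{symbol},
\[
s_F=Z_ps_{F_1}+u,\qquad\|u\|\ll(\epsilon^c+R^{-1/8}\vartheta^{-C})\cN(F),
\]
and $u$ is supported near $o$. Since $Z_p$ commutes with $P_x$,
\[
\|\one_{S_0}P_xs_F\|\ll B^C(\epsilon^A\|s_{F_1}\|+\|u\|).
\]
As $\epsilon^A=\vartheta^2$, this proves (a).

\emph{Step 2: the imaginary part lies on a flat.} By Lemma \ref{location}(b) and the choice of $k$, the set $\Sigma_R\setminus S_0$ is covered by the $W$-orbits of $O(R^{C\sigma})$ balls $\mathcal B$ of the following kind. The radius is $2\epsilon^{A^2}R$. The center $\Lambda_1=\Lambda_\tau+O(R)$ lies on a flat $V$ of dimension $k$, and $d_{k-1}(\Lambda_1)\gg\epsilon^A$.

Fix such a ball, and let $W_V$ be the pointwise stabilizer of $V$. The fixed space of an element of $W$ is a flat. Therefore
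\begin{equation}\label{gap}
|\ip{\alpha}{\Lambda_1}|\gg\epsilon^AR\ \text{ for roots $\alpha$ not vanishing on $V$},\qquad
|w\Lambda_1-\Lambda_1|\gg\epsilon^AR\ \text{ for }w\notin W_V .
\end{equation}
We claim that $\im\Lambda\in V$ for every $\Lambda\in\Sigma_R\cap\mathcal B$.

By \cite[Thm.~16.10]{Kn}, every irreducible unitary representation of $G^\circ$ is unitarily induced from a representation $\pi_1\otimes e^{i\nu}$ of a real parabolic subgroup $M_1A_1N_1$. Here $\pi_1$ is irreducible and unitary with real infinitesimal character, and $\nu\in\mathfrak a_1^*$. After conjugating $\mathfrak a_1^*$ into the real span of the roots, we have $\nu=\im\Lambda$.

Changing $\nu$ within $\mathfrak a_1^*$ keeps the induced representation unitary, and does not change its restriction to $K^\circ$. So for $\nu'\in\mathfrak a_1^*$ we have $\Lambda+i\nu'\in\Sigma$ and
\[
D(\Lambda+i\nu')^2=D(\re\Lambda)^2+|\nu+\nu'|^2 .
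\]
Choose $\nu'$ of length $\epsilon^{2A}R$ such that $|\ip{\alpha}{\nu'}|\gg|\nu'|$ for every root $\alpha$ not vanishing on $\mathfrak a_1^*$. Then $\Lambda+i\nu'\in\Sigma_{2R}$, so it lies within $\epsilon^{A^2}R$ of a flat $V'$ of dimension $k$.

Let $\alpha$ be a root vanishing on $V'$. Then $\ip{\alpha}{\Lambda+i\nu'}\ll\epsilon^{A^2}R$. By \eqref{gap}, $\alpha$ vanishes on $V$. Hence $\ip{\alpha}{\nu'}\ll\epsilon^{A^2}R$, and so $\alpha$ vanishes on $\mathfrak a_1^*$. Thus $V'$ contains both $V$ and $\mathfrak a_1^*$. Comparing dimensions gives $\mathfrak a_1^*\subset V$, which proves the claim.

\emph{Step 3: invariant coordinates.} Let $(\ell_i)$ be a basis of linear forms which is generic for the vectors $w\Lambda_1-\Lambda_1$. Put
\[
Q_i(z,\zeta)=\prod_{w\in W}\frac{z-\ell_i(w\zeta-\Lambda_1)/R}{1+|\ell_i(w\Lambda_1-\Lambda_1)|/R}.
\]
The coefficients of $Q_i$ in $z$ are invariant polynomials in $\zeta$, of degree at most $|W|$ and of norm $O(1)$. Let $q_1,\dots,q_{m_1}$ be the real and imaginary parts of all these coefficients, as functions on $\Sigma$. They are restrictions of invariant polynomials, because the adjoint of a central element is central. By Lemma \ref{location}(b), after multiplying them by a small constant we have
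\begin{equation}\label{growth}
|q_l(\Lambda)|\le\tfrac12\max(1,D(\Lambda)/4R)^{|W|},\qquad\Lambda\in\Sigma .
\end{equation}

Let $\zeta\in\mathcal B$. By \eqref{gap}, $|Q_i|\gg\epsilon^{2A|W|}$ on the circle $|z|=\epsilon^{2A}$. The zeros inside this circle are those with $w\in W_V$. The average over $W_V$ is the orthogonal projection $\mathrm{pr}_V$ onto $V$. So
\[
\frac1{2\pi\sqrt{-1}}\oint_{|z|=\epsilon^{2A}} z\,\frac{\partial_zQ_i}{Q_i}\,dz=|W_V|\,\ell_i(\mathrm{pr}_V\zeta-\Lambda_1)/R .
\]
The left side is Lipschitz in the coefficients of $Q_i$, with constant $O(R^{C\sigma})$. Together with Step 2, this shows that for $\Lambda,\Lambda'\in\Sigma_R\cap\mathcal B$
\begin{equation}\label{lip}
|\im\Lambda-\im\Lambda'|\le|\mathrm{pr}_V(\Lambda-\Lambda')|\ll R^{1+C\sigma}\max_l|q_l(\Lambda)-q_l(\Lambda')| .
\end{equation}

\emph{Step 4: the multipliers.} Let $n_1\asymp R$ be odd, and let $\Phi(u)=\cos(n_1\arccos u)/(n_1u)$. This is a polynomial, equal to $\pm\sin(n_1\arcsin u)/(n_1u)$ on $[-1,1]$. It satisfies
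\[
|\Phi(u)|\ge2/\pi\quad(|u|\le1/n_1),\qquad|\Phi(u)|\le\min(1,|n_1u|^{-1})\quad(|u|\le1),
\]
and $|\Phi(u)|\le|2u|^{n_1}$ for real $u$ with $|u|\ge1$. For an integer vector $\mathbf j=(j_l)$ with $|j_l|\le n_1/2$, put
\[
f_{\mathbf j}=h_m(D)\prod_{l=1}^{m_1}\Phi(q_l-j_l/n_1),\qquad m=m_1|W|n_1 .
\]
Let $S_{\mathbf j}$ be the $W$-orbit of the set of $\Lambda\in\Sigma_R\cap\mathcal B$ with $|q_l(\Lambda)-j_l/n_1|\le1/n_1$ for all $l$. These sets cover $\Sigma_R\cap\mathcal B$. We have $|f_{\mathbf j}|\gg1$ on $S_{\mathbf j}$, and (c) follows from \eqref{lip}.

Where $D\le4R$, the arguments of $\Phi$ lie in $[-1,1]$, and so $\sum_{\mathbf j}|f_{\mathbf j}|^2\ll1$. Where $D\ge4R$, the product over $l$ is at most $(D/2R)^m$ by \eqref{growth}. Then \eqref{hm} gives $|f_{\mathbf j}|\ll m^{1/2}2^{-m}$, and the sum is again $O(1)$. Collecting the pairs $(S_{\mathbf j},f_{\mathbf j})$ from all the balls $\mathcal B$, we obtain (b).
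\end{proof}

\subsection{The sharp cutoff}
When all the $\beta_j$ are large, the jumps of $\Np$ are too large for \eqref{window} to hold. In that case we show that the relevant part of the spectrum is a sparse set.

\begin{lemma}\label{sharp}
There are real multipliers $f^\pm\ll1$ such that
\[
f^--O(R^{-10})\le\one_{[0,R]}(D)\le f^++O(R^{-10})\quad\text{on }\Sigma,
\]
and $\ip{(f^+-f^-)s}{s}\ll R^{-c}\cN(F)^2$ for $s=s_F$ as in Lemma \ref{frame}.
\end{lemma}

\begin{proof}
Suppose first that $d$ is odd or that $\beta_n\le R^{2-\eta_0}$. Let $h^\pm$ be Selberg's majorant and minorant of $\one_{[-R,R]}$ of exponential type $2\pi$ \cite{Va}. They are even and integrable, and $h^+(x)-h^-(x)\ll(1+|x-R|)^{-2}$ for $x\ge0$. Take $f^\pm=h^\pm(D)$, and use Lemma \ref{frame}(b) and \eqref{window}.

Now let $d$ be even and $\beta=\beta_n>R^{2-\eta_0}$. Then $\ft$ is a Cartan subalgebra of $\g$. Let $\Psi$ be the set of weights $\alpha$ of $\p_\C$ with $\ip\lambda\alpha>0$, and let $\rho_\Psi$ be their half sum. Thus $\ip\lambda\alpha\ge\beta$ on $\Psi$, and $e_\tau=2\ip{\lambda}{\rho_\Psi}$. Let $\pi$ be an irreducible unitary representation of $G^\circ$ which contains $\tau^\circ$ and has $D\le4R$.

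Suppose that $\pi$ contains a $K^\circ$-type whose highest weight $\lambda'$ is $\lambda$ minus a sum of $k\le c\beta$ elements of $\Psi$. Applying the first claim of Lemma \ref{first} to this type gives
\[
-\pi(\Omega)+|\lambda'+\rho_c|^2-|\rho_c|^2\ge2\ip{\lambda'}{\rho_\Psi}.
\]
Hence $D^2\ge2\ip{\lambda}{\lambda-\lambda'}-O(k^2)\ge k\beta$, and so $k\le16R^{\eta_0}$. Choose such a $\lambda'$ with $k$ maximal. Then no highest weight of $\pi|_{K^\circ}$ is obtained from $\lambda'$ by subtracting between $1$ and $n$ elements of $\Psi$.

The weight $\lambda''=\lambda'-\rho_\Psi$ is dominant for $\kk$. Indeed, let $\alpha$ be a simple root of $\kk$. If $\ip\lambda\alpha\le c\beta$, the reflection in $\alpha$ preserves $\Psi$, so $\ip{\rho_\Psi}{\alpha}=0$. Otherwise $\ip{\lambda''}{\alpha}\ge c\beta-O(R^{\eta_0})>0$.

Let $\mathbb S^+\oplus\mathbb S^-$ be the spin module of $\p$. The weights of $\mathbb S^+$ (resp.\ $\mathbb S^-$) are $-\rho_\Psi$ plus the sums of an even (resp.\ odd) number of distinct elements of $\Psi$. The weight $-\rho_\Psi$ is the only one which minimizes $\ip\lambda\cdot$. So it is the lowest weight of a constituent $V_{\rho_\Psi}^*$ of $\mathbb S^+$. Since $V_{\lambda'}\subset V_{\lambda''}\otimes V_{\rho_\Psi}$, the type $V_{\lambda''}$ occurs in $\pi\otimes\mathbb S^+$.

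A highest weight in a tensor product is the highest weight of one factor plus a weight of the other. So, by the choice of $\lambda'$, the type $V_{\lambda''}$ does not occur in $\pi\otimes\mathbb S^-$. The Dirac operator therefore vanishes on it. By Parthasarathy's formula \cite{Pa}, the square of that operator acts on this type by a fixed non-zero multiple of $\pi(\Omega)+|\rho|^2-|\lambda''+\rho_c|^2$, where $\rho$ is a half sum of positive roots of $\g$. Hence
\[
\pi(\Omega)=|\lambda'-\rho_\Psi+\rho_c|^2-|\rho|^2 .
\]

There are $O(R^{\eta_0\dim\h})=O(R^{1/4})$ possibilities for $\lambda'$. So $D^2$ takes $O(R^{1/4})$ values on $\Sigma_{4R}$. Distinct values differ by $\gg1$, because the Killing form is rational on weights. Let $\Phi_1$ be the Lagrange polynomial which agrees with $\one_{[0,R^2]}$ at these values. Then $|\Phi_1(x^2)|\le x^{CR^{1/4}}$ for $x\ge4R$. By \eqref{hm}, the multiplier $f^+=f^-=\Phi_1(D^2)h_{\lceil R\rceil}(D)$ equals $\one_{[0,R]}(D)+O(R^{-10})$ on $\Sigma$.
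\end{proof}

\section{Bounds for the non-central classes}

Fix a rational basis of $\g$. We say that $\gamma\in\bG(\Q)$ has \emph{height at most} $H\ge2$ if the entries of $\Ad\gamma^{\pm1}$ have absolute value at most $H$ and a common denominator at most $H$. There are $O(H^C)$ such elements.

\begin{lemma}\label{off}
Let $\gamma\in\bG(\Q)$ be non-central, of height at most $H$. Let $u,s\in L^2(G,\tau)$, with $s$ supported within distance $1/R$ of $o$. Then
\[
\int_{G_B}|\ip{L(x^{-1}\gamma x)u}{s}|\,dx\ll(BH)^CR^{-1/4}\|u\|\|s\| .
\]
\end{lemma}

\begin{proof}
The square of the integrand is at most $\|s\|^2$ times the integral of $|u|^2$ over the ball of radius $1/R$ around $x^{-1}\gamma^{-1}xo$. By Cauchy--Schwarz and Fubini, it suffices to show that for every $w\in X$ the set
\[
\mathcal E=\{x\in G_B:\dist(x^{-1}\gamma^{-1}xo,w)\le1/R\}
\]
has measure $O((BH)^CR^{-1/2})$. On $\mathcal E$, the function $f(x)=\|\Ad(x^{-1}\gamma^{-1}x)\|_{\mathrm{HS}}^2$ takes values in an interval of length $O((BH)^C/R)$.

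Let $G$ act on $\operatorname{End}(\g)$ by conjugation. Then $\p$ acts by symmetric operators. Write $\Ad\gamma^{-1}=\xi_0+\xi$, where $\xi_0$ lies in the commutant of $\ad\p$ and $\xi$ is orthogonal to that commutant. Both subspaces are $G$-stable. So $f(x)-|x^{-1}\cdot\xi|^2$ is unchanged when $x$ is multiplied on the right by an element of $\exp\p$.

If $\xi=0$, then $\Ad\gamma$ fixes the non-compact ideals of $\g$ pointwise. Being rational, it also fixes their Galois conjugates, which span $\g_\C$. Since $\gamma$ is not central, $\xi\ne0$. The commutant is defined over $\overline\Q$, so Liouville's inequality gives $|\xi|\gg H^{-C}$.

No non-zero vector orthogonal to the commutant is killed by $\p$. So for each $x\in G_B$ there is $e_a\in\p$ with $|e_a\cdot x^{-1}\cdot\xi|\gg(BH)^{-C}$. Let $\mathcal E_a$ be the part of $\mathcal E$ on which this holds. For $x\in\mathcal E_a$ and $|t|\le1$,
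\[
\frac{d^2}{dt^2}f(x\exp te_a)=4\,|\exp(-te_a)\cdot e_a\cdot x^{-1}\cdot\xi|^2\gg(BH)^{-C}.
\]
Thus every segment $\{x\exp te_a:0\le t\le1\}$, $x\in G$, meets $\mathcal E_a$ in a set of length $O((BH)^CR^{-1/2})$. Integrating over $x\in G_{3B}$ and summing over $a$ completes the proof.
\end{proof}

\begin{lemma}\label{partial}
For $s=s_F$ as in Lemma \ref{frame},
\[
\int_{G_B}\Bigl|\,\|\one_{[0,R]}(D)P_xs\|^2-|Z_\Gamma|\,\|\one_{[0,R]}(D)s\|^2\Bigr|\,dx\ll B^CR^{-c}\cN(F)^2 .
\]
\end{lemma}

\begin{proof}
Apply \eqref{unfold} with $u=f^\pm s$ and $u'=s$. The central elements contribute $|Z_\Gamma|\ip{f^\pm s}{s}$. The other elements which contribute have height $O(B^C)$, and Lemma \ref{off} applies to them. Now use Lemma \ref{sharp}, on $G$ and on $\Gamma\backslash G$.
\end{proof}

\section{Almost cuspidal image}

\subsection{Hecke operators}
In this subsection $\bG$ is simply connected and $\Gamma=\bG(\Q)\cap K_f$, with $K_f\subset\bG(\A_f)$ compact and open. By strong approximation, $\Gamma\backslash G=\bG(\Q)\backslash\bG(\A)/K_f$. The letter $p$ now denotes a prime.

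We use the following consequence of Langlands' spectral decomposition \cite[Ch.~V, VI]{MW}. The orthogonal complement of the cusp forms in $L^2(\bG(\Q)\backslash\bG(\A))$ is a direct integral of irreducible unitary representations $\Pi$. Almost every $\Pi$ is a subquotient of a representation induced from a cuspidal representation $\varpi$, not necessarily unitary, of the Levi factor of a proper standard parabolic subgroup. We call such $\Pi$ \emph{Eisenstein}. The next lemma is a variant of the construction in \cite[\S3]{FL}.

\begin{lemma}\label{hecke}
There are a set $\mathcal P$ of primes of positive density, a finite set $\mathcal H$ in the real span of the coroots in $\h$, and self-adjoint spherical Hecke operators $\theta_{p,H,t}$ on $\bG(\Q_p)$, for $p\in\mathcal P$, $H\in\mathcal H$ and $t\in\R$, with the following properties.

\textup{(a)} $\theta_{p,H,t}(1)=0$ and $\|\theta_{p,H,t}\|_2\ll1$. On the support of $\theta_{p,H,t}$ we have $\|\Ad g\|_p\le p^C$.

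\textup{(b)} Let $\Pi$ be Eisenstein with $\Pi^{K_f}\ne0$, and let $\Lambda$ represent the infinitesimal character of $\Pi_\infty^\vee$. Then there is $H\in\mathcal H$ such that $\theta_{p,H,t}$ acts on $\Pi^{K_f}$ by a scalar $\ge1/2$ whenever $|t-\im\Lambda(H)|\log p\le c$.
\end{lemma}

\begin{proof}
For each proper standard Levi subgroup fix a non-trivial central cocharacter $\chi$ defined over $\Q$. Let $\mathcal H$ consist of the elements of $\h$ conjugate to one of the $d\chi(1)$.

Let $\Pi$ come from the representation $\varpi$ and the parabolic subgroup $\mathbf P$. Composing the central character of $\varpi$ with $\chi$ gives an idele class character $\omega$ of $\Q$. The set $\mathbf P(\A_f)\backslash\bG(\A_f)/K_f$ is finite, and the induced representation has a $K_f$-fixed vector. So the conductor of $\omega$ divides an integer $q$ which depends only on $K_f$.

Let $\mathcal P$ consist of the large primes $p\equiv1\pmod q$ which split completely in a splitting field of $\bG$. For these primes the component $K_p$ of $K_f$ is hyperspecial, and we give it mass $1$. For some $H\in\mathcal H$ we have $\omega_\infty(y)=y^{-\Lambda(H)}$ for $y>0$. Since $\omega$ is trivial on $\Q^\times$, it follows that $\omega_p(p)=p^{\Lambda(H)}$ for $p\in\mathcal P$. Conjugate $\chi$ into a split maximal torus over $\Q_p$, and view it as a character of the dual torus. The Satake parameter $z$ of $\Pi_p$ then satisfies
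\begin{equation}\label{satake}
\chi(wz)=p^{\Lambda(H)}\quad\text{for some }w\in W .
\end{equation}

Identify the monic polynomials of degree $|W|$ with points $\mathbf c\in\C^{|W|}$, and fix a small $c>0$. Let $\mathcal A$ be the closed set of polynomials with a root in the sector $|\arg u|\le c$, the origin included. Let $\mathcal T$ be the compact set of those with all roots on the unit circle. Let $\mathcal T'\subset\mathcal T$ consist of those with no root in $|\arg u|<2c$.

There is a real polynomial $\Theta$ in $\re\mathbf c$ and $\im\mathbf c$ such that
\[
\Theta\ge1\text{ on }\mathcal A,\qquad|\Theta|\le2\text{ on }\mathcal T,\qquad\Theta\le1/4\text{ on }\mathcal T'.
\]
To see this, let $\mathcal T$ lie in $|\mathbf c|\le\varrho$. Take a continuous function with values in $[0,9/8]$, equal to $9/8$ on $\mathcal A$ and to $0$ on $\mathcal T'$. Approximate it within $1/16$ by a polynomial on $|\mathbf c|\le4\varrho$. Then add a sufficiently high even power of $|\mathbf c|/2\varrho$.

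By the Satake isomorphism there is a self-adjoint Hecke operator $\theta'$ whose eigenvalue on a unitary unramified representation with parameter $z$ is
\[
\Theta\Bigl(\prod_{w\in W}\bigl(u-p^{-it}\chi(wz)\bigr)\Bigr).
\]
The weights in its Satake transform lie in a fixed finite set, which gives the support condition. The Plancherel formula gives $\|\theta'\|_2\le2$.

By Macdonald's formula \cite{Mac}, the spherical Plancherel measure is a probability measure on the compact dual torus, with density bounded uniformly in $p$. As $\chi$ is non-trivial, the mean $\theta'(1)$ is at most $1/4+O(c)\le1/2$. Take $\theta_{p,H,t}=\theta'-\theta'(1)\one_{K_p}$. Property (b) follows from \eqref{satake}.
\end{proof}

\subsection{Amplification}
We return to general $\bG$ and $\Gamma$. Let $\Pr$ be the orthogonal projection onto the cuspidal subspace.

\begin{lemma}\label{almost}
Let $F$ be supported in the unit ball, and put $s=s_F$. Then
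\[
\int_{G_B}\|(1-\Pr)\one_{[0,R]}(D)P_xs\|^2\,dx\ll B^CR^{-c}\cN(F)^2 .
\]
\end{lemma}

\begin{proof}
We first reduce to the setting of Lemma \ref{hecke}. The group $K$ meets every component of $G$. For $k\in K$, the section $L(k)s$ is a test function of the same kind, built from $\tau(k)v$ and $\Ad(k)\ft$. So it suffices to integrate over $G_B\cap G^\circ$.

Let $\Gamma'$ be a torsion free principal congruence subgroup of the simply connected cover which maps into $\Gamma$. Pullback and summation over the fibers of $\Gamma'\backslash X\to\Gamma\backslash X$ are bounded, and adjoint up to a constant. Both preserve cuspidality and commute with $\Delta_\tau$. So they commute with $\Pr$ and with $\one_{[0,R]}(D)$. Summation takes the Poincar\'e series for $\Gamma'$ to a fixed multiple of that for $\Gamma$. Finally, $s$ is a section of the subbundle attached to $\tau^\circ$. This gives the reduction.

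Let $N$ be a small power of $R$. For $H\in\mathcal H$ and $t\in\R$, let $\theta$ be the average of the $\theta_{p,H,t}$ over the primes $p\le N$ in $\mathcal P$. By Lemma \ref{hecke}(a) the summands have disjoint supports in $\bG(\A_f)$. Hence $\|\theta\|_2^2\ll N^{-1}\log N$.

Apply Lemma \ref{localize}. By part (c) of that lemma and Lemma \ref{hecke}(b), for each $j\ge1$ there is a family $\mathcal F_j$ of $O(R^{C\sigma}\log N)$ such averages with the following property: on every Eisenstein $\Pi$ with $\Lambda\in S_j$, some member of $\mathcal F_j$ acts by a scalar $\ge1/2$. The spectral decomposition therefore gives
\begin{equation}\label{amp}
\|(1-\Pr)\one_{[0,R]}(D)P_xs\|^2\ll\|\one_{S_0}P_xs\|^2+\sum_{j\ge1}\sum_{\theta\in\mathcal F_j}\|\theta P_xf_js\|^2 .
\end{equation}

Adelically, $P_xu$ is the sum over $\bG(\Q)$ of the translates of $L(x)u\otimes\one_{K_f}$. Unfolding gives
\[
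\|\theta P_xu\|^2=\sum_{\gamma\in\bG(\Q)}a_\theta(\gamma)\ip{L(x^{-1}\gamma x)u}{u}.
\]
Here $a_\theta(\gamma)$ is the inner product of the function $g\mapsto\theta(g^{-1})$ with its translate by $\gamma$. So $|a_\theta(\gamma)|\le\|\theta\|_2^2$, and $a_\theta(\gamma)=0$ unless $\Ad\gamma^{\pm1}$ has denominator $O(N^C)$. The double sum in \eqref{amp} thus equals
\[
\sum_\gamma\ip{L(x^{-1}\gamma x)u_\gamma}{s},\qquad u_\gamma=\sum_{j\ge1}\sum_{\theta\in\mathcal F_j}a_\theta(\gamma)|f_j|^2s .
\]
The section $u_\gamma$ does not depend on $x$, and it is supported in a fixed ball. By Lemma \ref{localize}(b),
\[
\|u_\gamma\|\ll R^{C\sigma}N^{-1}(\log N)^2\|s\| .
\]
For $x\in G_B$, only elements of height $O((BN)^C)$ contribute. We bound the central ones trivially, and the others by Lemma \ref{off}. The integral of \eqref{amp} over $G_B$ is then
\[
\ll B^C\bigl(R^{-2c_\sigma}+R^{C\sigma}N^{-1/2}+R^{C\sigma}N^CR^{-1/4}\bigr)\cN(F)^2 .
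\]
Choose $N$ with $N^C=R^{1/8}$, and then choose $\sigma$ small enough.
\end{proof}

\section{Bounds in the cusps}

Let $\mathcal K$ be the image of $G_B$ in $\Gamma\backslash G$. Cusp forms of type $\tau$ extend into the cusps up to a height which grows with $\lambda$. Since $\lambda$ is not bounded in terms of $R$, the next estimate must not lose even a power of $\log|\lambda|$.

\begin{lemma}\label{cusps}
The complement of $\mathcal K$ has volume $O(B^{-c})$. It is the disjoint union of right $K$-invariant sets $\mathcal C_1$ and $\mathcal C_2$ such that:

\textup{(a)} $\int_{\mathcal C_1}\|P_xs_F\|^2dx\ll B^{-c}\cN(F)^2$ for every $F$ supported in the unit ball;

\textup{(b)} $\int_{\mathcal C_2}|\phi|^2\ll R^{-2}\|\phi\|^2$ for every cuspidal eigenfunction $\phi$ with $D\le R$.
\end{lemma}

\begin{proof}
We may assume that $\bG$ is isotropic. Let $P_0=N_0M_0A_0$ be the Langlands decomposition of a minimal rational parabolic subgroup, with $A_0\subset\exp\p$. By reduction theory \cite[\S\S13, 15]{Bo}, $\Gamma\backslash G$ is covered by the images of finitely many sets $g_0\omega A_0(t)K$. Here $g_0\in\bG(\Q)$, the set $\omega\subset N_0M_0$ is compact, and $A_0(t)$ is defined by $\alpha(a)\ge t$ for all simple $\Q$-roots $\alpha$. Every set of this form maps to $\Gamma\backslash G$ with bounded multiplicity.

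For a simple root $\alpha$, let $N^\alpha$ and $M^\alpha$ be the unipotent radical and the Levi factor of the corresponding maximal parabolic subgroup. Let $\g^\alpha$ be the real Lie algebra of the $\Q$-simple factor containing $N^\alpha$, and let $\lambda^\alpha$ be the component of $\lambda$ in $\g^\alpha$. The Lie algebra $\mathfrak n^\alpha$ meets every simple ideal of $\g^\alpha$ non-trivially, so none of these ideals is compact. For $a\in A_0(t)$, the operator $\Ad(a^{-1})$ has norm $O(\alpha(a)^{-1})$ on $\mathfrak n^\alpha$.

Divide $A_0(t)$ into unit boxes $\mathfrak b$ in the coordinates $\log\alpha(a)$. For each box choose $a\in\mathfrak b$, let $\alpha$ be a simple root for which $\alpha(a)$ is maximal, and put $z=\alpha(a)$. The set $g_0\omega\mathfrak bK$ has volume $O(1/z)$. It lies in $G_B$ unless $z\gg B^c$. For $z_0\ge2$ there are $O((\log z_0)^C)$ boxes with $z\le z_0$. This proves the volume bound.

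Let $\mathcal C_2$ be the part of the complement of $\mathcal K$ covered by the boxes with $z\ge(R+|\lambda^\alpha|)^2$, and let $\mathcal C_1$ be the rest.

\emph{Proof of} (b). For $Y\in\g^\alpha$ we have $\|Y\phi\|\ll(R+|\lambda^\alpha|)|Y|\|\phi\|$. This is clear for $Y\in\kk$. For $Y\in\p$ it follows from Lemma \ref{first}, since Schur orthogonality gives
\[
\sum_{e_b\in\p\cap\g^\alpha}\|e_b\phi\|^2=\dim(\tau)\sum_{e_b\in\p\cap\g^\alpha}\|e_b\phi_v\|^2 .
\]
For fixed $g\in\omega A_0(t)K$, the function $u\mapsto\phi(g_0ug)$ has mean zero on a fixed compact quotient of $N^\alpha$. Apply the Poincar\'e inequality on this quotient. A derivative along $Y\in\mathfrak n^\alpha$ is a right derivative of $\phi$ along $\Ad(g^{-1})Y\in\g^\alpha$.

Now integrate over the $g$ in a larger Siegel set whose $A_0$-component satisfies $\alpha(a)\gg(R+|\lambda^\alpha|)^2$. By left invariance of the Haar measure and bounded multiplicity, the mass of $\phi$ on the boxes attached to $g_0$ and $\alpha$ is $O((R+|\lambda^\alpha|)^{-2}\|\phi\|^2)$. This proves (b).

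\emph{Proof of} (a). Fix a box with $z<(R+|\lambda^\alpha|)^2$, and let $S$ be the image of $g_0\omega\mathfrak bK$. It suffices to prove
\begin{equation}\label{box}
\int_S\|P_xs_F\|^2dx\ll z^{-c}\|F\|_\infty^2 .
\end{equation}
For this we may replace $z$ by $\max(z,1)$. Put $\mathfrak B_\varrho=\{\exp(Y)o:Y\in\p,\ |Y|_*\le\varrho\}$. By \eqref{unfold},
\[
\|P_xs_F\|^2\ll\|F\|_\infty^2\int_{|y|\le1}\#\{\gamma\in\Gamma:x^{-1}\gamma x\exp(Y)o\in\mathfrak B_1\}\,dy .
\]
The vector fields in \eqref{left} show that $\exp(-Y)\mathfrak B_1\subset\mathfrak B_3$ when $|Y|_*\le1$. Also $S\exp(Y)$ lies in the image $S'$ of $g_0\omega'\mathfrak b'K$, where $\omega'$ is a fixed larger compact set and $\mathfrak b'\supset\mathfrak b$ has bounded diameter. Substitute $x\exp(-Y)$ for $x$. The left side of \eqref{box} is then at most a constant times
\begin{equation}\label{count}
\|F\|_\infty^2\int_{S'}\#\{\gamma\in\Gamma:x^{-1}\gamma xo\in\mathfrak B_3\}\,dx .
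\end{equation}

Let $\g_i$ be a simple ideal of $\g^\alpha$ in which $\lambda$ has the largest component. Let $X_i$ be the corresponding factor of $X$, and let $\dist_i$ be the distance between projections to $X_i$. The algebra $\kk\cap\g_i$ acts faithfully and irreducibly on $\p\cap\g_i$. By faithfulness there is $e_b\in\p\cap\g_i$ with $r_b^2\gg R+|\lambda^\alpha|$, and hence $r_b\gg z^{1/4}$.

Write $x^{-1}\gamma xo=\exp(Y')o$. If $k^{-1}x^{-1}\gamma xko\in\mathfrak B_3$, then $\ip{\Ad(k^{-1})Y'}{e_b}\ll z^{-1/4}$. By irreducibility, this function of $k$ has norm $\gg\dist_i(\gamma xo,xo)$ on each component of $K$. By \eqref{remez}, the set of such $k$ has measure $O(z^{-c})$ whenever $\dist_i(\gamma xo,xo)\ge z^{-1/8}$.

Since $S'$ is right $K$-invariant, the integral in \eqref{count} is $O(I(z^{-1/8})+z^{-c}I(1))$, where
\[
I(\varrho)=\int_{S'}\#\{\gamma\in\Gamma:\dist(\gamma xo,xo)\le1,\ \dist_i(\gamma xo,xo)\le\varrho\}\,dx .
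\]
By unfolding, $I(\varrho)$ is at most the volume of the set of $w\in X$ for which some $w'\in g_0\omega'\mathfrak b'o$ satisfies $\dist(w,w')\le1$ and $\dist_i(w,w')\le\varrho$.

Translate by $(g_0a)^{-1}$. The set $a^{-1}\omega'\mathfrak b'o$ lies in a fixed bounded set, and within $O(1/z)$ of the orbit $M^\alpha o$. The projection of this orbit to $X_i$ is a closed submanifold of positive codimension. Hence $I(\varrho)\ll\varrho+1/z$ for $\varrho\le1$, and \eqref{box} follows.
\end{proof}

\section{Main Theorem}

We can now prove the theorem of the introduction, which we restate in the present notation.

\begin{theorem*}
There is $\delta>0$ such that, for all large $R$ and uniformly in $\tau$,
\[
\Nc(T_\tau+R^2,\tau)=\vol(\Gamma\backslash X)\,\Np(T_\tau+R^2,\tau)\bigl(1+O(R^{-2\delta})\bigr),
\]
and $\Np(T_\tau+R^2,\tau)\asymp M$.
\end{theorem*}

\begin{proof}
The second claim is part of Lemma \ref{planch}. Write $\Nc$ and $\Np$ for the two counting functions. Fix a smooth $F_0\ge0$ of integral $1$, supported in the unit ball. For $R^{-1}\le\eta\le1$ put $F(y)=\eta^{-d}F_0(y/\eta)$ and $s=s_F$. Then $\cN(F)\ll\eta^{-C}$.

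Let $\phi$ be a cuspidal unit eigenfunction with $D\le R$. Since $\mathcal C_2$ is right $K$-invariant, Lemma \ref{cusps}(b) gives $\int_{\mathcal C_2}|\phi_v|^2\ll R^{-2}/\dim(\tau)$. By Lemma \ref{frame}(a),
\[
M\int_{\mathcal K\cup\mathcal C_1}|\ip{\phi}{P_xs}|^2dx=1+O(\eta).
\]
Sum this over an orthonormal basis of such $\phi$. On $\mathcal C_1$ we use Bessel's inequality and Lemma \ref{cusps}(a). This gives
\[
(1+O(\eta))\frac{\Nc}{M}=\int_{\mathcal K}\|\Pr\one_{[0,R]}(D)P_xs\|^2dx+O(\eta^{-C}B^{-c}).
\]
By Lemmas \ref{almost} and \ref{partial}, the integral equals
\[
|Z_\Gamma|\vol(\mathcal K)\,\|\one_{[0,R]}(D)s\|^2+O(\eta^{-C}B^CR^{-c}).
\]
We have $|Z_\Gamma|\vol(\mathcal K)=\vol(\Gamma\backslash X)+O(B^{-c})$. By Lemma \ref{frame}(b) and $\Np\asymp M$, it follows that for small $\eta$
\[
\frac{\Nc}{\vol(\Gamma\backslash X)\Np}=1+O\bigl(\eta+\eta^{-C}(B^{-c}+B^CR^{-c})\bigr).
\]
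Take $B$ to be a small power of $R$, and then take $\eta^{-1}$ to be a much smaller one. All the exponents depend only on $\bG$.
\end{proof}

From now on we decrease $\delta$ when necessary, and assume that $\delta\le1/2$.

\begin{proof}[Proof of Corollary \ref{cor1}]
We have $E=U+e_\tau$ and $e_\tau\asymp\beta_1$. If $U\ge\max(U_0,E/2)$, combine \eqref{main} with Lemma \ref{planch} and \eqref{nu}.

Otherwise $E^{-\delta}+\beta_1/E\gg1$, so we only need $\Nc(T,\tau)\ll\dim(\tau)E^{d/2}$. If $U<0$, the count is zero. If $U\ge0$, then $\beta_1\le E$, and the bound follows from the theorem with $E+U_0$ in place of $U$.

If $T\ge0$, then $\beta_1\ll c_\tau^{1/2}\le E^{1/2}$, so the term $\beta_1/E$ may be omitted. As $T\to\infty$, the quotient of the two sides of \eqref{weyl} is therefore $(1+c_\tau/T)^{d/2}(1+o(1))$, uniformly in $\tau$. This gives the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
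The space $L^2_{\mathrm{cusp}}(\Gamma\backslash G)$ is the sum over $\tau$ of $\dim(\tau)$ copies of the cuspidal subspace of $L^2(\Gamma\backslash G,\tau)$. On each copy the Laplacian acts as $\Delta_\tau+2c_\tau$. By Corollary \ref{cor1}, the number of eigenvalues $\le S$ is
\[
C(\Gamma\backslash X)\sum_{c_\tau\le S}\dim(\tau)^2\bigl((S-c_\tau)^{d/2}+O(S^{d/2-\delta})\bigr).
\]
The sum $\sum_{c_\tau\le y}\dim(\tau)^2$ counts the eigenvalues of the compact manifold $K/Z_\Gamma$. By \cite{Ho}, it equals $C(K/Z_\Gamma)y^{\dim K/2}(1+O(y^{-1/2}))$ for $y\ge1$. The Riemannian volumes satisfy $\vol(\Gamma\backslash G)=\vol(\Gamma\backslash X)\vol(K/Z_\Gamma)$. Partial summation and the beta integral now give the result.
\end{proof}

\end{document}
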